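\documentclass[12pt]{article}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\alg}{\mathrm{ALG}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\pay}{\mathrm{pay}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ssText}{\textsc{Stochastic Scheduling}}

\title{Reservation Values for Stochastic Scheduling:\\ The Adaptivity Gap of List Policies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\ssText{} asks us to run $n$ jobs without preemption on $m$ identical machines, knowing only the distributions of their independent sizes. The objective is the expected weighted sum of completion times. Most known algorithms are \emph{list policies}, which fix the order of the jobs in advance. How much such a policy must lose against the optimal adaptive one has been an open question.

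We determine this loss up to a constant factor: for all $m\ge 2$ and $n\ge m^4$ it is $\Theta\big(\frac{\log n}{m}+\log\log n\big)$. The upper bound is achieved in polynomial time, and allows arbitrary distributions, weights and release dates. It also holds with $n$ replaced by the largest squared coefficient of variation $\Delta$, for which the best published ratio was $O(\sqrt{\Delta})$. The list is built from reservation values, and the analysis resembles the histogram argument that Gergatsouli and Tzamos used for \textsc{Pandora's Box}.
\end{abstract}

\section{Introduction}
A scheduler often has to commit a machine to a job before learning how long the job will take. If the job turns out to be long, the machine is lost for a while, and if this happens on every machine, all the remaining jobs wait. The scheduler must decide which risks to take early and which to postpone.

The standard model for this decision is \ssText{}. We have $m$ identical machines and $n$ weighted jobs with independent random sizes, and we minimize the expected weighted sum of completion times. An optimal policy may choose each job based on everything it has observed, so it can be an exponentially large decision tree. A \emph{list policy} is described by a single permutation. The worst-case ratio between the best list policy and the optimal policy is the \emph{adaptivity gap} of list policies.

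On one machine, and without release dates, sorting by expected size over weight is optimal~\cite{Rot66}. This rule is called WSEPT. On several machines its ratio is $O(1+\Delta)$~\cite{MSU99}, where $\Delta$ is the largest squared coefficient of variation of a size, and the tight bound $\Theta(\sqrt\Delta)$ was obtained recently~\cite{ASV26}. For unit weights there are lists with ratio $O(\log^2 n+m\log n)$~\cite{IMP15}. Gupta, Moseley and Zhou~\cite{GMZ23} asked whether the dependence on both $\Delta$ and $m$ can be overcome. For Bernoulli sizes and unit weights they bounded the gap by $\sqrt m\cdot\mathrm{polylog}(n)$. To our knowledge, no super-constant lower bound for general lists has been published.

\subsection{Our Contribution}
We give a list policy with a \textbf{better approximation} guarantee in a \textbf{more general} model, and show that this guarantee is \textbf{tight} among lists. Throughout, $D=4+\min\{n/m,\Delta\}$.
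\begin{itemize}
\item \textbf{Better approximation}: for $m\ge2$ we compute, in polynomial time, a list with ratio $O\big(\frac{\log D}{m}+\log\log D\big)$ against the optimal adaptive policy (Theorem~\ref{thm:main}). The ratio is always $O(\log D)$, and it is $O(\log\log D)$ once $m\ge\log D$. This is an exponential improvement in the dependence on $\Delta$.
\item \textbf{Generality}: the guarantee holds for arbitrary distributions, weights and release dates. With release dates, the best published ratio was $2+\Delta$~\cite{Sch08}.
\item \textbf{Tightness}: for every $m\ge2$ and $D\ge m^3$, no list does asymptotically better, even for Bernoulli sizes and unit weights (Theorem~\ref{thm:lower}). In particular, the gap is $\Theta(\log n)$ on two machines, and $\Theta(\log\log n)$ when $\log n\le m\le n^{1/4}$.
\end{itemize}
We do not determine the gap when $D<m^3$, or the best ratio achievable by efficient policies that reorder the jobs adaptively. We have not optimized constants.

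Our approach has parallels with the work of Gergatsouli and Tzamos~\cite{GT23} on \textsc{Pandora's Box} with correlations. They rank boxes by Weitzman's reservation values~\cite{Weit79}. Extending the histogram method of~\cite{FLT04}, they bound what the algorithm pays at each step by quantiles of two histograms of the optimum, one for opening costs and one for values. We rank jobs by an analogous reservation value, and bound each round of our list by quantiles of two histograms, one for completion times and one for the price of machine time. The extra difficulty is that a started job cannot be taken back. Rare events in which all machines are blocked can dominate the cost, so we must match their probability under the optimum up to a constant factor. We do this by embedding an arbitrary policy in a Poisson process.

\subsection{Related Work}
The closest works are~\cite{IMP15,GMZ23}. Both postpone jobs that are likely to be long. From~\cite{GMZ23} we take three ideas: checkpoints at which the remaining weight halves, the distinction between small jobs that add volume and large jobs that block machines, and postponing several sets of jobs at once. They postpone one set for each of $O(\log n)$ job sizes. We postpone one set for each \emph{price}, and fewer prices are needed.

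Lower bounds were known for narrower classes of policies. Index policies, which rank a job by looking at that job alone, lose $\Omega(\Delta^{1/4})$~\cite{EFMM19}, and fixed assignments of jobs to machines lose $\Omega(\Delta)$~\cite{SSU16}. Our list depends on the whole instance, so it is in neither class. Bounds on WSEPT that are linear in $\Delta$ were refined in~\cite{JS18}.

For Bernoulli sizes, adaptive policies have been obtained by dynamic programming. Antoniadis et al.~\cite{AHSU25} give a PTAS for a constant number of sizes and a quasi-polynomial $O(\log n)$-approximation. Hwang~\cite{Hwa26} gives a QPTAS and a polynomial-time $m$-approximation. Solving the problem exactly is \#P-hard~\cite{MPUZ26}.

\section{Preliminaries}\label{sec:prelim}
There are $m\ge2$ machines and $n$ jobs. Job $j$ has a weight $w_j>0$, a release date $r_j\ge0$ and a size $X_j\ge0$. The sizes are independent, with means $\nu_j\in(0,\infty)$, and $\Delta=\max_j\mathrm{Var}(X_j)/\nu_j^2$ may be infinite. A job started at time $S_j\ge r_j$ completes at $C_j=S_j+X_j$, and is \emph{running} during $[S_j,C_j)$. Jobs are started one at a time, each at a moment when fewer than $m$ jobs are running. We minimize
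\[\E\Big[\sum_j w_jC_j\Big].\]
Running times refer to finitely supported distributions given explicitly. We write $a\lesssim b$ if $a\le cb$ for an absolute constant $c$, and we set
\[p_j(t)=\Pr[X_j>t],\qquad u_j(t)=-\ln(1-p_j(t)),\qquad v_j(t)=\E[X_j\mathbf 1\{X_j\le t\}].\]
We always have $(1-p_j)u_j\le p_j\le u_j$ for $p_j<1$, and $u_j\le p_j+p_j^2\le2p_j$ for $p_j\le1/2$.

\paragraph{Benchmarks.} A \emph{list policy} starts the jobs in a fixed order, each as early as possible. A \emph{fully-adaptive} policy chooses the next job and its start time based on its observations. For the upper bound we even let it see the size of a job as soon as it starts that job. It never sees the size of an unstarted job, so $S_j$ and $X_j$ are independent.

\paragraph{Histograms.} Fix any fully-adaptive policy and let $\opt<\infty$ be its cost. From now on $S_j$ and $C_j$ refer to this policy. Let $U(t)$ be the total weight of the jobs with $C_j>t$, and let $\bar U(t)=\E[U(t)]$. The \emph{completion histogram} is $h(y)=\min\{t\ge0:\bar U(t)\le y\}$. Then
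\[\int_0^\infty h=\int_0^\infty\bar U=\opt,\qquad \sum_jw_jp_j(t)\le\bar U(t),\qquad\sum_jw_j\nu_j\le\opt.\]
The letter $x$ always denotes a power of two with integer exponent, called a \emph{level}. For nonincreasing $f\ge0$ and $c>0$, comparing with the area over each interval $(cx/2,cx]$ gives
\begin{equation}\label{eq:hist}
\sum_x x\,f(cx)\le\frac2c\int_0^\infty f.
\end{equation}

\subsection{The WSEPT Order}
Given an index $I=(I_j)$, sort the jobs by nonincreasing $I_j$, breaking ties in a fixed way. Let $\Top(I,x)$ be the longest prefix of total weight at most $x$. The set $\Top(\nu/w,x)$ consists of the jobs that WSEPT runs last. Define
\[A(x)=\frac1m\sum_{j\notin\Top(\nu/w,x)}\nu_j .\]
The next lemma is essentially from~\cite{MSU99}. A proof is included in Appendix~\ref{apn:prelim}.

\begin{lemma}\label{lem:wsept}
$\sum_x xA(x)\le4D\cdot\opt$.
\end{lemma}

\subsection{Poisson Estimates}
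Let $\Gamma_1<\Gamma_2<\cdots$ be the points of a rate-one Poisson process, and let $N(z)$ be the number of points in $[0,z]$. Put
\[Q(z)=\Pr[\Gamma_m\le z],\qquad \kappa(z)=\frac z{m-z}\quad(0\le z<m).\]
Thus $Q(z)=\Pr[N(z)\ge m]$ for $z\ge0$. It approximates the probability that all machines are blocked when $z$ long jobs are expected. Changing $z$ by about $\kappa(z)$ changes this probability by a constant factor. The following estimates are also proved in Appendix~\ref{apn:prelim}.

\begin{lemma}\label{lem:poisson}
\begin{enumerate}
\item[(a)] $Q$ is $1$-Lipschitz, $Q(z)\le2z^2/m^2$, and $Q(m-\sqrt m/2)\gtrsim1$. For $\gamma\ge0$, $Q(me^{-\gamma})\le\exp(-m\gamma^2/(2+\gamma))$.
\item[(b)] If $0<z\le m-\sqrt m/2$ and $0\le k\le2\kappa(z)$ is an integer, then $\Pr[N(z)\ge m-k]\lesssim Q(z)$.
\item[(c)] If $a$ is an integer, $0<z\le a$ and $0\le\delta\le z$, then $\Pr[N(z-\delta)\ge a]\le e^{-\delta(a-z)/z}\,\Pr[N(z)\ge a]$.
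\item[(d)] If $0<y<m$ and $0\le\delta\le\frac{y}{2(m-y+\sqrt m)}$, then $Q(z)\le Q(y)+e\,Q(z-\delta)$ for every $z$.
\end{enumerate}
\end{lemma}

\section{Competing with the Fully-Adaptive}\label{sec:main}
We build the list from its end. At each level $x$ we postpone a few sets of jobs, each of weight at most $x$. The approximation ratio is proportional to the number of these sets.

\paragraph{Reservation Values.} For a price $\theta>0$, the \emph{reservation value} of job $j$ is
\[\sigma_j(\theta)=\min\big\{t\ge0:\ \Pr[X_j>t]\le\min\{\theta w_j,1/2\}\big\}.\]
It is the time scale at which the risk of losing a machine to $j$ drops to the priced weight of $j$. We call $j$ \emph{risky} at $(\theta,t)$ if $\sigma_j(\theta)>t$, that is, if $p_j(t)>\min\{\theta w_j,1/2\}$. For every $t$, the risky jobs form a prefix of the order by $\sigma(\theta)$. A single order therefore serves all times.

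\paragraph{Prices.} At level $x$ we use prices $\theta=g/x$. Here $g$ measures the expected number of long jobs that we avoid by postponing weight $x$. A very small $g$ does not affect the blocking probability, and a very large $g$ makes it negligible. To fix the range in between, let
\[\lambda=\frac{\ln D}m,\qquad\gamma=2\lambda+2\sqrt\lambda,\qquad y_0=me^{-\gamma},\qquad d^*=m-y_0+\sqrt m.\]
Since $\gamma^2\ge2\lambda(2+\gamma)$, Lemma~\ref{lem:poisson}(a) gives $Q(y_0)\le D^{-2}$. Choose powers of two $g_0\in[\frac{y_0}{8d^*},\frac{y_0}{2d^*}]$ and $g_1\in[16d^*,64d^*]$, and note that $g_0\le\sqrt m/2$. Let $\G$ be the set of powers of two from $g_0/2$ to $g_1$.

We have $d^*/\sqrt m\le1+\sqrt m\min\{1,\gamma\}\le1+4\sqrt{\ln D}$, as one sees by treating $\lambda\le1$ and $\lambda>1$ separately. Also $g_1/g_0\le512\,e^\gamma(d^*)^2/m$. Hence
\begin{equation}\label{eq:G}
|\G|\lesssim\frac{\log D}m+\log\log D.
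\end{equation}

\paragraph{Admissible Times.} Fix a level $x$. A time $t$ is \emph{light} if $\sum_jw_jp_j(t)\le x/32$. In that case the jobs with $p_j(t)>1/2$ weigh at most $x/16$. So we can define $g_x(t)$ as the smallest power of two $g\ge g_0$ for which the jobs risky at $(g/x,t)$ weigh at most $x$. Times after a light time are light, and $g_x(t)$ is nonincreasing in $t$. With $\theta=g_x(t)/x$, let
\[P_x(t)=\Top(\sigma(\theta),x)\cup\Top(\sigma(\theta/2),x).\]
The first of these two sets contains all jobs risky at $(\theta,t)$, so
\begin{equation}\label{eq:safe}
p_j(t)\le\min\{\theta w_j,1/2\}\qquad\text{for all }j\notin P_x(t).
\end{equation}
A light time $t$ is \emph{admissible} if
\[\sum_{j\notin P_x(t)}p_j(t)+\frac{g_x(t)}8\le m+\sqrt m.\]

\begin{algorithm}[ht]
\KwIn{Jobs with weights, release dates and size distributions; $m\ge2$ machines.}
\ForEach{level $x<\sum_jw_j$}{
$t_x\leftarrow$ the smallest admissible power of two that is at least $A(x)/D$\;
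$H(x)\leftarrow\Top(\nu/w,x)\cup\Top(r,x)\cup\Top(v(t_x)/w,x)\cup P_x(t_x)$\;
$H(x)\leftarrow H(x)\cup\bigcup_{g\in\G}\Top(\sigma(g/x),x)$\;}
For levels $x\ge\sum_jw_j$, let $H(x)$ be the set of all jobs\;
$\ell_j\leftarrow\min\{x:j\in H(x)\}$ for every job $j$\;
List the jobs by nonincreasing $\ell_j$\;
\caption{List scheduling with reservation values.}\label{alg:main}
\end{algorithm}

\begin{theorem}\label{thm:main}
Algorithm~\ref{alg:main} is an $O\big(\frac{\log D}m+\log\log D\big)$-approximation for \ssText{} against the fully-adaptive optimum.
\end{theorem}

The algorithm runs in polynomial time. Levels below $\min_jw_j$ have $H(x)=\emptyset$ and can be skipped. Every time beyond the largest possible size is admissible, so the search for $t_x$ is short. For general distributions, $t_x$ exists by Lemma~\ref{lem:compare} below.

\paragraph{Rounds.} Let $O_x=\{j:\ell_j>x\}$, a prefix of the list that is disjoint from $H(x)$. Let $F_x$ be the time at which the list policy starts the last job of $O_x$, or $0$ if $O_x$ is empty. \emph{Round} $x$ starts the jobs $J_x=O_x\setminus O_{2x}$ and has length $T_x=F_x-F_{2x}$.

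Each $H(x)$ weighs at most $(|\G|+5)x$. Only jobs with $\ell_j\le2x$ wait during round $x$, and they weigh at most $4(|\G|+5)x$. The cost of the list therefore satisfies
\begin{equation}\label{eq:alg}
\alg\le\sum_jw_j\nu_j+4(|\G|+5)\sum_xx\,\E[T_x].
\end{equation}
It remains to prove $\sum_xx\,\E[T_x]\lesssim\opt$. From here on we only consider levels with $J_x\ne\emptyset$, except in Lemma~\ref{lem:compare}, which holds at every level.

\subsection{Comparing at a Fixed Time}
We first show that no policy can avoid many more long jobs than the ones it leaves unfinished.

\begin{lemma}\label{lem:embed}
Fix $\tau,\theta>0$ and numbers $0\le a_j\le\min\{u_j(\tau),2\theta w_j\}$ with sum $a$.
\begin{enumerate}
\item[(i)] For every $y>0$, $\Pr[U(\tau)>y]\ge Q(a-2\theta y)$.
\item[(ii)] For every $t\le\tau$, the expected number of jobs of size at most $\tau$ that are running at time $t$ is at most $m-a+2\theta\bar U(t)$. In particular, $a\le m+2\theta\bar U(\tau)$.
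\end{enumerate}
\end{lemma}

\begin{proof}
(i) We generate the sizes from the Poisson process, using a pointer that starts at $0$. When the policy starts job $j$, advance the pointer by $a_j$, but stop early if it meets a new point. If it does, \emph{mark} $j$ and draw $X_j$ conditioned on $X_j>\tau$. This happens with probability $1-e^{-a_j}\le p_j(\tau)$, so for an unmarked job we can draw $X_j$ in a way that gives it the correct law overall. By the strong Markov property, the run of the policy has the correct distribution.

Suppose that $a-2\theta y>0$ and $U(\tau)\le y$. The jobs completed by time $\tau$ are unmarked, and their $a_j$ sum to at least $a-2\theta y$. Let $j^*$ be the last of them to start. After $j^*$, the pointer is at position at least $a-2\theta y$. Every job marked before $j^*$ is still running when $j^*$ starts, so there are at most $m-1$ such jobs. Hence $\Gamma_m>a-2\theta y$, which proves the claim.

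(ii) All jobs with $S_j\le t$ and $X_j>\tau$ are running at time $t$. Since $p_j(\tau)\ge(1-p_j(\tau))a_j$, their expected number is
\[\sum_j\Pr[S_j\le t]\,p_j(\tau)\ge\sum_ja_j\Pr[S_j\le t,\,X_j\le\tau]\ge\sum_ja_j\Pr[C_j\le t]\ge a-2\theta\bar U(t).\]
At most $m$ jobs are running in total.
\end{proof}

\begin{lemma}\label{lem:compare}
Let $t$ be light at level $x$, and let $\Lambda^\circ=\sum_{j\notin P_x(t)}u_j(t)$. Then
\[Q(\Lambda^\circ)\le D^{-2}+3\Pr[U(t)>x/16].\]
Moreover, every $t>0$ with $t\ge h(x/32)$ is admissible.
\end{lemma}

\begin{proof}
If $t\ge h(x/32)$ then $\bar U(t)\le x/32$, so $t$ is light. We prove both claims together. Write $g=g_x(t)$, $\theta=g/x$, $P'=\Top(\sigma(\theta/2),x)$ and $q=\Pr[U(t)>x/16]$. Set $a_j=u_j(t)$ for $j\notin P_x(t)$, which is at most $2\theta w_j$ by~\eqref{eq:safe}. The other $a_j$ are zero unless specified below.

If $g>g_0$, the jobs risky at $(\theta/2,t)$ weigh more than $x$, by minimality of $g$. They then include all of $P'$ and the next job in that order.

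\emph{Case 1: $g>g_0$ and $P'$ weighs more than $x/2$.} For each $j\in P'$ with $p_j(t)\le1/2$, set $a_j=\theta w_j/2$. This is at most $p_j(t)$ because $j$ is risky. These jobs weigh at least $x/2-x/16$, so $a\ge\Lambda^\circ+7g/32$. Lemma~\ref{lem:embed}(i) with $y=x/16$ gives $Q(\Lambda^\circ)\le q$. If $\bar U(t)\le x/32$, part~(ii) gives $a\le m+g/16$. Then $\Lambda^\circ+g/8\le m$, and $t$ is admissible.

In the two remaining cases $a=\Lambda^\circ$. Lemma~\ref{lem:embed} gives $Q(\Lambda^\circ-g/8)\le q$, and also $\Lambda^\circ\le m+g/16$ when $\bar U(t)\le x/32$. In both cases we will have $g\le\sqrt m$, which implies admissibility.

\emph{Case 2: $g>g_0$ and $P'$ weighs at most $x/2$.} The next job $b$ after $P'$ has $w_b>x/2$, so $p_b(t)<1/16$ by lightness. Since $b$ is risky, $p_b(t)>\theta w_b/2>g/4$. Hence $g<1/4$ and $q\ge p_b(t)>g/4$. As $Q$ is $1$-Lipschitz, $Q(\Lambda^\circ)\le q+g/8\le2q$.

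\emph{Case 3: $g=g_0$.} Here $g\le\sqrt m/2$, and Lemma~\ref{lem:poisson}(d) with $y=y_0$ gives $Q(\Lambda^\circ)\le D^{-2}+eq$.
\end{proof}

\subsection{Summing over the Rounds}\label{subsec:rounds}
For the analysis only, define
\[\tau_x=2\max\{h(x/32),\,A(x)/D\},\qquad\Lambda_x(s)=\sum_{j\in O_x}u_j(s),\qquad\mu_x=m+2\sqrt m-\Lambda_x(\tau_x).\]
We call $\tau_x$ the \emph{horizon} of round $x$. The quantity $\mu_x$ estimates how many machines are not blocked at that time scale. By Lemma~\ref{lem:compare} we have $t_x\le\tau_x$.

Let $g_x^*=g_x(t_x)$. By~\eqref{eq:safe} and lightness, $\sum_{j\in O_x}p_j(t_x)^2\le g_x^*/32$. Together with admissibility and $u_j\le p_j+p_j^2$, this gives
\begin{equation}\label{eq:base}
\Lambda_x(s)+g_x^*/16\le m+\sqrt m\qquad\text{for all }s\ge t_x.
\end{equation}
In particular, $\mu_x\ge\sqrt m+g_x^*/16$.

To bound the length of a round, we give up $m-k$ machines to the largest jobs and spread all other work over the remaining $k$. The next lemma, proved in Appendix~\ref{apn:main}, shows that some choice of $k$ is good.

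\begin{lemma}\label{lem:park}
Let $0\le z_1\le m+\sqrt m$, $\mu=m+2\sqrt m-z_1$ and $v\ge0$. Let $\varphi\ge0$ be nonincreasing on $(0,\infty)$ and zero on $[z_1,\infty)$. Then
\[\E\Big[\min_{1\le k\le m}\frac1k\Big(v+\sum_{i>m-k}\varphi(\Gamma_i)\Big)\Big]\lesssim\frac v\mu+\E[\varphi(\Gamma_m)].\]
\end{lemma}

\begin{lemma}\label{lem:round}
Let $V_x=\sum_{j\in J_x}v_j(t_x)$. Then
\[\E[T_x]\lesssim\tau_x+\int_{\tau_x}^\infty Q(\Lambda_x(s))\,ds+\frac{V_x}{\mu_x}.\]
\end{lemma}

\begin{proof}
Write $\tau=\tau_x$. If $j\in O_x$ then $j\notin\Top(r,x)$, so the jobs released at time $r_j$ or later weigh more than $x$. Hence $r_j\le h(x)\le\tau$.

It follows that throughout $[F_{2x}+\tau,F_x)$ the list policy runs $m$ jobs of $O_x$. Each of them either belongs to $J_x$ or has size greater than $\tau$. Let $Y_1\ge Y_2\ge\cdots$ be the sizes greater than $\tau$ in $O_x$, padded with zeros. At every moment, at least $k$ of the running jobs are not among the $m-k$ largest of these. Thus, for every $k\in\{1,\dots,m\}$,
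\[T_x\le\tau+\frac1k\Big(\sum_{j\in J_x}X_j\mathbf 1\{X_j\le\tau\}+\sum_{i>m-k}Y_i\Big).\]

For $j\in O_x$, draw $X_j'$ from the law of $X_j$ conditioned on $X_j\le\tau$. Independently, draw a Poisson process on $(\tau,\infty)$ with $u_j(s)$ expected points above each $s\ge\tau$. The maximum of $X_j'$ and these points has the law of $X_j$, so we take it to be $X_j$.

Let $Z_1\ge Z_2\ge\cdots$ be the points of all these processes, padded with zeros. Then $Y_i\le Z_i$. The sequence $(Z_i)$ is distributed as $(\varphi(\Gamma_i))$, where $\varphi(z)=\sup\{s\ge\tau:\Lambda_x(s)>z\}$ for $z<\Lambda_x(\tau)$, and $\varphi(z)=0$ otherwise.

The first sum in the bound on $T_x$ is at most $\sum_{j\in J_x}X_j'$, which is independent of $(Z_i)$. A minimum of linear functions is concave, so by Jensen's inequality we may replace this sum by its mean $v$. Since $p_j(\tau)\le1/2$ on $O_x$,
\[v\le2\sum_{j\in J_x}v_j(\tau)\le2V_x+2\tau\sum_{j\in O_x}\big(p_j(t_x)-p_j(\tau)\big)\le2V_x+2\tau\big(\Lambda_x(t_x)-\Lambda_x(\tau)\big)\le2V_x+2\tau\mu_x.\]
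The last step uses~\eqref{eq:base}. Now apply Lemma~\ref{lem:park} with $z_1=\Lambda_x(\tau)$, and observe that $\E[\varphi(\Gamma_m)]\le\tau+\int_\tau^\infty Q(\Lambda_x(s))\,ds$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By~\eqref{eq:G} and~\eqref{eq:alg}, it suffices to multiply each of the three terms in Lemma~\ref{lem:round} by $x$, sum over the levels, and show that the result is $O(\opt)$.

\paragraph{Bounding the horizon cost.} Inequality~\eqref{eq:hist} and Lemma~\ref{lem:wsept} give
\begin{equation}\label{eq:horizon}
\sum_xx\tau_x\lesssim\opt.
\end{equation}

\paragraph{Bounding the blocking cost.} We claim that for every $s\ge\tau_x$,
\begin{equation}\label{eq:block}
Q(\Lambda_x(s))\le D^{-2}+3\Pr[U(s)>x/16].
\end{equation}
This is clear if $\Lambda_x(s)\le y_0$. Otherwise~\eqref{eq:base} gives $g_x(s)\le g_x^*\le16d^*$. Both $g_x(s)$ and $g_x(s)/2$ then lie in $\G$, so $P_x(s)\subseteq H(x)$, and the claim follows from Lemma~\ref{lem:compare}.

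We use~\eqref{eq:block} for $s\le DA(x)$. For larger $s\ge\tau_x$, Markov's inequality gives $\Lambda_x(s)\le2\sum_{j\in O_x}p_j(s)\le2mA(x)/s$. Hence $Q(\Lambda_x(s))\le8A(x)^2/s^2$ by Lemma~\ref{lem:poisson}(a). Altogether,
\[\int_{\tau_x}^\infty Q(\Lambda_x(s))\,ds\le\frac{9A(x)}D+3\int_0^\infty\Pr[U(s)>x/16]\,ds.\]
Multiply by $x$ and sum. The first term contributes $O(\opt)$ by Lemma~\ref{lem:wsept}. So does the second, because the levels below $16U(s)$ sum to at most $32U(s)$.

\paragraph{Bounding the volume cost.} Let $\rho_x=x/\mu_x$, the price that round $x$ pays per unit of work. We must bound $\sum_x\rho_xV_x$, and we do so by showing that the optimum pays similar prices.

Let $R_x(t)$ be the expected number of jobs of size at most $\tau_x$ that the optimum is running at time $t$. Apply Lemma~\ref{lem:embed}(ii) with $\theta=g_x^*/x$, with $a_j=u_j(\tau_x)$ on $O_x$ and $a_j=0$ elsewhere. Since $g_x^*\le16\mu_x$, we obtain
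\begin{equation}\label{eq:rate}
\rho_xR_x(t)\le x+32\bar U(t)\qquad\text{for all }t\le\tau_x.
\end{equation}

Define $\rho(t)=\max\{\rho_x:\tau_x>2t\}$, or $0$ if there is no such level. We charge each job at this rate during the second half of its execution in the optimum:
\[\pay_j=\E\int_{C_j-X_j/2}^{C_j}\rho(t)\,dt.\]
A job charged at time $t$ has size at most $2t$. It is therefore counted in $R_x(t)$ for the level $x$ that attains $\rho(t)$. By~\eqref{eq:rate} and~\eqref{eq:horizon},
\[\sum_j\pay_j\le\sum_x\frac{x\tau_x}2+32\int_0^\infty\bar U\lesssim\opt.\]
The \emph{payment histogram} gives job $j$ width $w_j$ and height $\pay_j/w_j$. Formally, $f(y)$ is the least $c\ge0$ such that the jobs with $\pay_j/w_j>c$ weigh at most $y$. Its area is $\sum_j\pay_j$.

Fix $x$, and let $q_j=\rho_x\tau_x\Pr[j\text{ is running at time }\tau_x/2,\ X_j\le\tau_x]$. Since $\bar U(\tau_x/2)\le x/32$, inequality~\eqref{eq:rate} gives $\sum_jq_j\le2x\tau_x$. A job started by time $\tau_x/2$ is either still running then, or has been charged at least $\rho_xX_j/2$. Hence every job satisfies
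\begin{equation}\label{eq:job}
\rho_x\,v_j(t_x)\Pr[S_j\le\tau_x/2]\le2\pay_j+q_j.
\end{equation}

It remains to handle the work that the optimum starts later. Let $\alpha=\max_{j\in J_x}v_j(t_x)/w_j$. Since $J_x$ is disjoint from $\Top(v(t_x)/w,x)$, the jobs with $v_j(t_x)/w_j\ge\alpha$ weigh more than $x$. We discard from them
\begin{itemize}
\item the jobs with $\pay_j/w_j>f(x/4)$, which weigh at most $x/4$;
\item the jobs with $q_j/w_j>8\tau_x$, which weigh at most $x/4$;
\item the jobs with $\Pr[S_j>\tau_x/2]>1/2$, which weigh at most $2\bar U(\tau_x/2)\le x/16$.
\end{itemize}
Some job survives, and applying~\eqref{eq:job} to it gives $\rho_x\alpha\le4f(x/4)+16\tau_x$. Now sum~\eqref{eq:job} over $J_x$:
\begin{align*}
\rho_xV_x&\le2\sum_{j\in J_x}\pay_j+2x\tau_x+\rho_x\alpha\sum_{j\in J_x}w_j\Pr[S_j>\tau_x/2]\\
&\le2\sum_{j\in J_x}\pay_j+3x\tau_x+\frac x8f(x/4).
\end{align*}
The sets $J_x$ are disjoint. Summing over $x$ and using~\eqref{eq:hist} and~\eqref{eq:horizon} gives $\sum_x\rho_xV_x\lesssim\opt$.
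\end{proof}

\section{Lower Bound}
We now show that a list really must postpone a separate set of jobs for each of these prices. Our instance has one group of jobs per price. An adaptive policy can observe which group is about to block the machines, and postpone only that group.

\begin{theorem}\label{thm:lower}
Let $m\ge2$ and $D\ge m^3$. There is an instance with at most $Dm$ jobs and $\Delta\le D$ on which every list policy costs $\Omega\big(\frac{\log D}m+\log\log D\big)$ times the optimum. The instance has Bernoulli sizes, unit weights and no release dates.
\end{theorem}

\begin{proof}
Let $K\ge1$ be an integer to be chosen later. For $i=1,\dots,K$ put
\[\kappa_i=\frac{\sqrt m}{8\cdot2^i},\qquad z_i=\frac{m\kappa_i}{1+\kappa_i},\qquad d_i=m-z_i,\qquad Q_i=Q(z_i),\qquad s_i=\frac1{Q_i}.\]
Then $\kappa(z_i)=\kappa_i$ and $d_i\ge\max\{\sqrt m,1.8\}$. Let $z_{K+1}=0$, $M_i=z_i-z_{i+1}$ and $\beta_i=M_i/\kappa_i$. We have $\beta_K=d_K$, and for $i<K$,
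\[\beta_i=\frac m{2(1+\kappa_i)(1+\kappa_{i+1})}\ge0.87,\]
the smallest value being at $m=2$ and $i=1$. Lemma~\ref{lem:poisson}(c) gives
\begin{equation}\label{eq:decay}
Q_{i+1}\le e^{-\beta_i}Q_i,\qquad\text{and so}\qquad s_{i+1}\ge2s_i.
\end{equation}

Let $B$ be the smallest multiple of $64$ that is at least $m^2/Q_K$. Group $G_i$ has $n_i=\lceil\beta_iB\rceil$ jobs. Each of them has an independent Poisson variable of mean $\theta_i=M_i/n_i\in[\frac{\kappa_i}{2B},\frac{\kappa_i}B]$, which we call its \emph{mass}. The job has size $s_i$ if this variable is positive, and size $0$ otherwise. The groups $G_i,\dots,G_K$ have total mass $z_i$.

\paragraph{The cost of a list.} Call the last $KB/64$ jobs of the list its \emph{suffix}. Let $\delta_i$ be the mass of the suffix jobs in $G_i,\dots,G_K$. Each suffix job adds at most $2/B$ to $\sum_i\delta_i/\kappa_i$, so this sum is at most $K/32$. At least $K/2$ indices $i$ therefore have $\delta_i\le\kappa_i/16$.

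Fix such an $i$, and let $y=z_i-\kappa_i\ge0.44z_i$. Then $Q(y)\le Q_i/e$ by Lemma~\ref{lem:poisson}(c). Since $m-y+\sqrt m\le3d_i$, part~(d) applies with $\delta=\delta_i$ and gives $Q(z_i-\delta_i)\ge Q_i/5$.

The probability that some job has a Poisson variable greater than $1$ is at most $m\kappa_1/(2B)\le Q_K/32$. So with probability at least $Q_i/6$, there are $m$ jobs of size at least $s_i$ before the suffix. In that event no suffix job starts before time $s_i$. By~\eqref{eq:decay}, with $s_0=0$, every suffix job has expected start time at least
\[\sum_{i:\ \delta_i\le\kappa_i/16}(s_i-s_{i-1})\frac{Q_i}6\ge\frac K{24}.\]
The list therefore costs $\Omega(K^2B)$.

\paragraph{The cost of an adaptive policy.} Let $k_i=\lceil\kappa_i\rceil$, and note that $k_i\le2d_i/3$. At time $0$, start the jobs of $G_K,G_{K-1},\dots,G_1$ in this order. Before each job of $G_i$, check whether at most $k_i$ machines are free. If so, raise an \emph{alarm of type $i$}, and let $\xi$ be the number of unstarted jobs of $G_i$. The first check always passes, and only one job is started between checks. So at least $k_i/2$ machines are free at the alarm. On these machines, list-schedule $G_1,\dots,G_{i-1}$ and then the rest of $G_i$.

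An alarm of type $i$ with $\xi\ge l$ requires $m-k_i$ nonzero sizes in a fixed set of jobs of mass $z_i-l\theta_i$. By Lemma~\ref{lem:poisson}(c), its probability is at most
\[e^{-l/(6B)}\,\Pr[N(z_i)\ge m-k_i]\lesssim e^{-l/(6B)}\,\frac{k_i}{\kappa_i}\,Q_i.\]
For $\kappa_i\ge1$ the last step is Lemma~\ref{lem:poisson}(b). For $\kappa_i<1$ it follows from $\Pr[N(z_i)=m-1]\le(m/z_i)Q_i$. Hence
\begin{equation}\label{eq:moments}
\E\big[\xi^a\,\mathbf 1\{\text{alarm of type }i\}\big]\lesssim B^a\,\frac{k_i}{\kappa_i}\,Q_i\qquad\text{for }a=0,1,2.
\end{equation}

After the alarm, a job waits at most the total size of its predecessors in the new list, divided by $k_i/2$. Given the alarm and $\xi$, the expected sum of the start times is thus at most
\[\frac2{k_i}\Big(\xi^2\theta_is_i+\sum_{l<i}M_ls_l\,(n_l+\dots+n_{i-1}+\xi)\Big).\]
Put $b_l=\beta_l+\dots+\beta_{i-1}\ge0.87(i-l)$. Then $M_l/\kappa_i\le2^{i-l}b_l$ and $n_l+\dots+n_{i-1}\le2b_lB$. Also $Q_is_l\le e^{-b_l}$ by~\eqref{eq:decay}. By~\eqref{eq:moments}, alarms of type $i$ contribute at most a constant times
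\[B+B\sum_{l<i}2^{i-l}\,b_l(1+b_l)\,e^{-b_l}\lesssim B+B\sum_{l<i}\big(2e^{-0.78}\big)^{i-l}\lesssim B.\]
Without an alarm, all jobs start at time $0$. The expected sizes sum to at most $m/Q_K\le B$. So the policy costs $O(KB)$, and the gap is $\Omega(K)$.

\paragraph{The size of the instance.} Both $n/m$ and $\Delta$ are at most $2B/\kappa_K$. By Stirling's formula,
\[Q_K\ge\Pr[N(z_K)=m]\ge\frac1{3\sqrt m}\exp\Big(-m\Big[\ln\Big(1+\frac1{\kappa_K}\Big)-\frac1{1+\kappa_K}\Big]\Big)\ge\frac{e^{-L}}{3\sqrt m},\]
where $L=\min\{64\cdot4^K,\ m(K+3)\}$. Here we bounded the bracket by $1/\kappa_K^2$ and by $K+3$. It follows that $2B/\kappa_K\lesssim m^22^Ke^L\le D^{2/3}e^{2L}$.

We may assume that $\frac{\log D}m+\log\log D$ exceeds a large constant, since otherwise the theorem is trivial. Choose the largest $K$ with $L\le(\ln D)/7$. Then $2B/\kappa_K\le D$, and $K=\Omega\big(\frac{\log D}m+\log\log D\big)$.
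\end{proof}

Taking $D=n/m$ in Theorem~\ref{thm:lower} and comparing with Theorem~\ref{thm:main} determines the gap.

\begin{corollary}
For $m\ge2$ and $n\ge m^4$, the adaptivity gap of list policies over instances with at most $n$ jobs is $\Theta\big(\frac{\log n}m+\log\log n\big)$. For $\Delta\ge m^3$, the gap over instances whose squared coefficients of variation are at most $\Delta$ is $\Theta\big(\frac{\log\Delta}m+\log\log\Delta\big)$.
\end{corollary}

\appendix
\section{Appendix}

\subsection{Proofs from Section~\ref{sec:prelim}}\label{apn:prelim}

\begin{proof}[Proof of Lemma~\ref{lem:wsept}]
Let $Z=\frac1m\sum_{i,j}\min\{\nu_iw_j,\nu_jw_i\}$, where the sum is over ordered pairs and includes $i=j$. Let $y_j$ be the total weight of the jobs up to and including $j$ in the order by nonincreasing $\nu/w$. Job $j$ counts in $A(x)$ exactly when $x<y_j$. Hence
\[\sum_xxA(x)\le\frac2m\sum_j\nu_jy_j\le2Z.\]
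Bounding each minimum by the geometric mean and applying Cauchy--Schwarz gives
\[Z\le\frac1m\Big(\sum_j\sqrt{w_j\nu_j}\Big)^2\le\frac nm\,\opt.\]

Now suppose that $\Delta$ is finite, and let $J$ be any set of jobs. The jobs of $J$ on one machine satisfy $\sum X_j(S_j+X_j/2)\ge(\sum X_j)^2/2$. Summing over the machines and using convexity,
\[\sum_{j\in J}X_j(S_j+X_j/2)\ge\frac1{2m}\Big(\sum_{j\in J}X_j\Big)^2.\]
Take expectations, and put $c_j=\E[S_j]+(1+\Delta)\nu_j/2$. This gives $\sum_{j\in J}\nu_jc_j\ge(\sum_{j\in J}\nu_j)^2/(2m)$. Apply this to $J=\{j:w_j/\nu_j>t\}$ and integrate over $t>0$ to get $\sum_jw_jc_j\ge Z/2$. Thus $Z\le2(1+\Delta)\opt$. The two bounds together give $Z\le2D\cdot\opt$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:poisson}]
Let $\pi_i(z)=e^{-z}z^i/i!$. The density of $\Gamma_m$ is $\pi_{m-1}$.

(a) The density is at most $1$. Markov's inequality for $N(z)(N(z)-1)$ gives $Q(z)\le z^2/(m(m-1))\le2z^2/m^2$. The number $Q(m-\sqrt m/2)$ is positive for each $m$, and has a positive limit by the central limit theorem. Finally, the Chernoff bound gives $Q(me^{-\gamma})\le\exp(-m(\gamma-1+e^{-\gamma}))$, and $e^{-\gamma}\ge\frac{2-\gamma}{2+\gamma}$.

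(b) Let $d=m-z$. For $\max\{0,m-k\}\le i<m$,
\[\frac{\pi_i(z)}{\pi_{i+k}(z)}\le\Big(\frac{m+k}z\Big)^k\le\exp\Big(\frac{k(d+k)}z\Big)\le\exp\Big(2+\frac{4z}{d^2}\Big)\le e^{18}.\]
Sum over these $i$, noting that $i+k\ge m$.

(c) For $i\ge a$ we have $\pi_i(z-\delta)=\pi_i(z)(1-\delta/z)^ie^\delta\le\pi_i(z)e^{-\delta(a-z)/z}$.

(d) The hypothesis implies $\delta\le y/2$ and $\delta\le\sqrt m$. For $t\ge y$,
\[\frac{\pi_{m-1}(t)}{\pi_{m-1}(t-\delta)}\le\exp\Big(\delta\,\frac{m-t+\delta}{t-\delta}\Big)\le\exp\Big(\delta\,\frac{m-y+\sqrt m}{y/2}\Big)\le e.\]
If $z>y$, integrate over $t\in[y,z]$. If $z\le y$, there is nothing to prove.
\end{proof}

\subsection{Proofs from Section~\ref{subsec:rounds}}\label{apn:main}

\begin{proof}[Proof of Lemma~\ref{lem:park}]
Let $d=\max\{m-z_1,\sqrt m/2\}$ and $z_0=m-d\ge0$. Then $\mu\le5d$.

Let $\zeta$ be the first $z\in[0,z_0]$ with $m-N(z)\le\kappa(z)$, and let $\mathcal E$ be the event that such a $z$ exists. Outside $\mathcal E$, set $\zeta=z_0$. We choose
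\[k=m-|\{i:\Gamma_i<\zeta\}|.\]
For $z<\zeta$ we have $m-N(z)>\kappa(z)\ge0$. Therefore $k\ge\max\{1,\kappa(\zeta)\}$, and
\begin{equation}\label{eq:k}
\frac1k\le\frac2{1+\kappa(\zeta)}=\frac{2(m-\zeta)}m.
\end{equation}

Since $m-N$ is nonincreasing and $\kappa$ is increasing, Lemma~\ref{lem:poisson}(b) gives, for $z\le z_0$,
\[\Pr[\mathcal E,\ \zeta\le z]=\Pr\big[N(z)\ge m-\lfloor\kappa(z)\rfloor\big]\lesssim\Pr[\Gamma_m\le z].\]
Integrating over level sets, every nonincreasing $\psi\ge0$ on $[0,z_0]$ satisfies
\begin{equation}\label{eq:dom}
\E[\psi(\zeta)\mathbf 1_{\mathcal E}]\lesssim\E[\psi(\Gamma_m)\mathbf 1\{\Gamma_m\le z_0\}].
\end{equation}

\paragraph{Bounding the term with $v$.} We show that $\E[1/k]\lesssim1/d$, which is $O(1/\mu)$. By~\eqref{eq:k} and~\eqref{eq:dom}, the contribution of $\mathcal E$ is at most a constant times
\[\frac1m\E\big[(m-\Gamma_m)\mathbf 1\{\Gamma_m\le z_0\}\big]\le\frac{\mathrm{Var}(\Gamma_m)}{md}=\frac1d.\]
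Outside $\mathcal E$ we have $k\ge m-N(z_0)$, and this variable has mean $d$ and variance at most $m$. The event that it is at least $d/2$ contributes at most $2/d$. The opposite event has probability at most $4m/d^2$ by Chebyshev's inequality. On it $1/k\le2d/m$ by~\eqref{eq:k}, so it contributes at most $8/d$.

\paragraph{Bounding the term with $\varphi$.} Our $k$ does not depend on $\varphi$. Except at countably many points, $\varphi$ is a nonnegative mixture of indicators of intervals $(0,z)$ with $z\le z_1$. By linearity it suffices to treat one such indicator, for which $\E[\varphi(\Gamma_m)]=Q(z)$.

The indices $i>m-k$ are exactly those with $\Gamma_i\ge\zeta$. Almost surely, a point can lie at $\zeta$ only on the event $\mathcal E$. By the strong Markov property,
\[\E\Big[\frac1k\sum_{i>m-k}\varphi(\Gamma_i)\Big]\le\Pr[\mathcal E,\ \zeta<z]+\E\Big[\frac{(z-\zeta)^+}k\Big].\]

Suppose first that $z\le z_0$. The first term is $O(Q(z))$. Since $\zeta<z$ implies $\mathcal E$, inequalities~\eqref{eq:k} and~\eqref{eq:dom} bound the second term by a constant times
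\[\frac1m\int_0^z(z-t)(m-t)\,\pi_{m-1}(t)\,dt=\frac1m\int_0^zt\,\pi_{m-1}(t)\,dt\le Q(z).\]
The equality is integration by parts, using $(t\,\pi_{m-1}(t))'=(m-t)\pi_{m-1}(t)$.

Now suppose that $z_0<z\le z_1$. Then $d=\sqrt m/2$, so $z-z_0\le3d$, and $Q(z)\gtrsim1$ by Lemma~\ref{lem:poisson}(a). The two terms sum to at most
\[1+\E\Big[\frac{(z_0-\zeta)^+}k\Big]+3d\,\E\Big[\frac1k\Big]\lesssim1\lesssim Q(z),\]
by the two bounds already proved.
\end{proof}

\end{document}
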